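\documentclass[11pt,letterpaper]{article}
\usepackage{amsmath,amsthm,amssymb,tikz,hyperref}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\ii}{\mathrm i}
\newcommand{\eps}{\epsilon}
\newcommand{\sP}{\ensuremath{\#\mathsf P}}
\newcommand{\GPE}{\ensuremath{\mathrm{GPE}_\times}}
\newcommand{\SAT}{\#\mathrm{SAT}}
\newcommand{\SP}{\textup{SMOOTHED-PERMANENT}}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\Match}{Match}
\DeclareMathOperator{\Err}{Err}
\DeclareMathOperator{\diag}{diag}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

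\title{Smoothed Complexity of Approximating the Permanent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that approximating the permanent of a complex matrix remains \sP-hard after adding noise that is \emph{polynomially larger} than the matrix. For every $\eps>0$, it is \sP-hard under randomized reductions to estimate $|\per(M+G)|$ within a factor of $2$, where $G$ is an $n\times n$ matrix of independent standard Gaussians and $M$ is a worst-case matrix with entries of modulus at most $n^{-1/2+\eps}$. The same holds for random signs and other centered subexponential noise.

Earlier hardness results for Gaussian matrices need superpolynomially small relative error. Our exponent $-1/2$ is the limit of what can be shown without proving the Permanent-of-Gaussians Conjecture of Aaronson and Arkhipov: hardness at any smaller exponent would imply that conjecture, which remains open.

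The proof builds a low-rank matrix whose large minors all have the same hard integer as a factor, up to an exponentially small error. This integer is the signed number of times that a contour of integration passes through a saddle point, so noise does not change it.
\end{abstract}

\section{Introduction}

The permanent is the canonical hard counting problem~\cite{Val79}, and for matrices with entries of both signs it is \sP-hard even to approximate~\cite{AA13}. The hard instances rely on almost exact cancellation among exponentially many terms, which a small perturbation destroys. Whether approximation stays hard for \emph{random} matrices is a basic open question~\cite{AA13,EM18}, and the case for quantum advantage in BosonSampling rests on it. For Gaussian matrices with a small common mean, approximation has turned out to be easy~\cite{EM18,JJL21,KL26a}. We settle the question in the smoothed model of Spielman and Teng~\cite{ST04}, where the means are chosen by an adversary.

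A \emph{noise distribution} is an efficiently samplable distribution $X$ on $\C$ with $\E X=0$ and $\E|X|^k\le k^k$ for all integers $k\ge1$. Examples are the standard real and complex Gaussians, uniform signs, and any scaled-down version of these.

\begin{definition}[$(X,\mu)$-\SP]\hfill

Let $X$ be a noise distribution and let $\mu=\mu(n)>0$. The input consists of a worst-case matrix $M\in\C^{n\times n}$ with $|M_{ij}|\le\mu$, and a matrix $G$ of independent samples from $X$. The task is to output a number within a factor of $2$ of $|\per(M+G)|$. For every $M$, the output must be correct with probability at least $1-1/n$.
\end{definition}

\begin{theorem}[Main Theorem]\label{thm:main}\hfill\\
For every $0<\eps\le1/2$ and every noise distribution $X$, the problem $(X,n^{-1/2+\eps})$-\SP{} is \sP-hard under randomized polynomial-time Turing reductions. This remains true if the approximation factor is relaxed to $\exp(n^{\eps/20})$ and the success probability to $1-\eps/20$.
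\end{theorem}

In the usual scaling of smoothed analysis, the worst-case entries have modulus at most $1$, and the theorem covers noise of every magnitude up to $n^{1/2-\eps}$. The same reduction goes further under a stronger assumption.

\begin{corollary}\label{cor:eth}
There is a constant $b$ such that, for every noise distribution $X$, a randomized polynomial-time algorithm for $(X,(\log n)^b/\sqrt n)$-\SP{} would solve $3$-SAT on $s$ variables in randomized time $2^{O(\sqrt s)}$. This would refute the randomized Exponential Time Hypothesis.
\end{corollary}

\subsection{Complexity context: smoothed vs average-case hardness}

In the problem \GPE, one is given a standard complex Gaussian matrix $G$ and parameters $\gamma,\delta>0$. One must estimate $\per G$ to relative error $\gamma$, with probability $1-\delta$, in time polynomial in $n$, $1/\gamma$ and $1/\delta$. The Permanent-of-Gaussians Conjecture~\cite{AA13} says that \GPE{} is \sP-hard. We do not prove this conjecture. However, any improvement of the exponent in Theorem~\ref{thm:main} would prove it.

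\begin{proposition}\label{prop:barrier}
Let $X$ be the standard complex Gaussian and let $\eps>0$. Then $(X,n^{-1/2-\eps})$-\SP{} reduces to \GPE{} in polynomial time.
\end{proposition}

For equal means, a reduction of this kind is due to Eldar and Mehraban~\cite{EM18}; see also~\cite[Section 9]{KL26a}. Appendix~\ref{app:barrier} gives the argument for general $M$.

\subsection{Historical context}

Valiant~\cite{Val79} proved in 1979 that exact computation of the permanent is \sP-hard. Lipton~\cite{Lip91} used polynomial interpolation to extend this to random matrices over finite fields, and Aaronson and Arkhipov~\cite{AA13} did the same for Gaussian matrices. Interpolation amplifies errors, so such proofs need very accurate answers. The strongest one we know, by Bouland, Datta, Fefferman and Hern\'andez~\cite{BDFH25}, uses a $\mathsf{BPP}^{\mathsf{NP}}$ reduction. It tolerates an error of $\exp(-O(n^{\delta}))$ times the typical value, for any $\delta>0$. That result concerns mean zero, where ours does not apply. We know of no earlier \sP-hardness result for constant-factor approximation under independent noise, even with adversarial means and noise of inverse-polynomial magnitude.

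On the algorithmic side, permanents can be approximated for nonnegative matrices~\cite{JSV04}, and in quasipolynomial time for complex matrices near the all-ones matrix~\cite{Bar16}. Eldar and Mehraban~\cite{EM18} gave a quasipolynomial algorithm for random matrices with unit variance and common mean $1/\mathrm{poly}(\log\log n)$. Ji, Jin and Lu~\cite{JJL21} lowered the mean to $1/\mathrm{poly}(\log n)$. Koehler and Leung~\cite{KL26a} reached mean $n^{-1/3+\eps}$ in polynomial time for complex Gaussians. Theorem~\ref{thm:main} shows that none of these algorithms extends to arbitrary means obeying the same bound, unless \sP{} has equally fast randomized algorithms.

\subsection{Intuition and roadmap}

We reduce from an integer $Z(H)$ attached to a graph $H$ on $m$ vertices. The permanent of $A+Y$ is a combination of the permanents of minors of $A$, with coefficients that are monomials in the noise $Y$. Suppose that $A$ has few distinct rows and columns, each repeated about $N\gg m$ times. Then one expects the deletion of a row and a column to cost a factor of about $1/N$. Noise of magnitude $\sigma$ then amplifies errors by at most $\exp(O(m^2\sigma^2))$, which is $e^{o(N)}$ for $\sigma\ll\sqrt N/m$. Repetition of rows and columns was used to average out noise by Boodaghians, Brakensiek, Hopkins and Rubinstein~\cite{BBHR20} in their work on Nash equilibria.

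For permanents, repetition is not enough. Even for the all-ones matrix, the noise changes the permanent by a factor of about $e^{\pm\sigma}$. If each term of $Z(H)$ received its own factor of this size, the cancellation between the terms would be lost.

\paragraph{First, we make all terms receive the same factor.}
The minors of our matrix are integrals over $m$ variables, one for each vertex of $H$. The contour for each variable crosses one ridge twice, in opposite directions, and the two crossings encode a bit. Edge factors suppress the choices of bits that violate a constraint. Every remaining choice can be deformed onto the \emph{same} contour through the same saddle point, leaving only a sign. The deformation is valid for all minors at once. In Section~\ref{sec:minors} we deduce that $\per(A+Y)\approx K\cdot Z(H)\cdot\Phi(Y)$, where $K$ is known and $\Phi(Y)$ depends on the noise.

\paragraph{Second, we remove that factor.}
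One expects $\log\Phi(Y)$ to be close to a low-degree polynomial without constant term. If so, the product of $\Phi(\omega Y)$ over all $D$th roots of unity $\omega$ is close to $1$. Section~\ref{sec:rotations} proves this by bounding the variance of the product directly, so we never need to take a logarithm or locate a zero.

\paragraph{The resulting reduction.}
Rotating the noise is equivalent to rotating the worst-case matrix. The reduction therefore queries $D$ rotations of one matrix, all with the same noise, and takes the geometric mean of the answers. Section~\ref{sec:reduction} gives the details.

\subsection{Additional related work}

Our bound on the amplification of errors is the second-moment calculation used for the all-ones matrix in~\cite{EM18}. Several ideas in our noise analysis appear, also for the all-ones matrix, in~\cite{KL26a}: the comparison with a matching polynomial, the expansion in connected diagrams, and the cancellation obtained by averaging over the phase of the noise. That paper reweights by the first one or two terms of the expansion. The product over rotations cancels all terms of degree below $D$, which lets us reach noise $n^{1/2-\eps}$.

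Permanents of positive semidefinite matrices are $\mathsf{NP}$-hard to approximate within exponential factors in the worst case~\cite{ENO25}. The matrix that we construct has rank at most $m+1$. Some growth of the rank is needed, because permanents of bounded rank can be computed in polynomial time~\cite{Bar96}.

\section{Preliminaries}\label{sec:prelim}

The letters $C$ and $c$ denote positive absolute constants that may change from line to line. A \emph{matching} is a set $P\subseteq[n]^2$, possibly empty, with no two elements in the same row or column. We write $Y^P=\prod_{(i,j)\in P}Y_{ij}$ and $\Match(Y)=\sum_PY^P$. Let $A_{-P}$ be $A$ with the rows and columns that meet $P$ deleted. Then
\begin{equation}\label{eq:expand}
\per(A+Y)=\sum_P Y^P\per A_{-P}.
\end{equation}
The entrywise product of matrices is written $Y\circ Y'$. As in~\cite{AA13}, random inputs can be sampled and read to any polynomial number of bits. Worst-case entries lie in $\mathbb Q[\ii]$.

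\subsection{The hard problem}

For a graph $H$, let
\[
Z(H)=\sum_{I\text{ independent in }H}(-1)^{|I|}.
\]
The \sP-hardness of approximating independence polynomials at negative activities is due to Bez\'akov\'a, Galanis, Goldberg and \v{S}tefankovi\v{c}~\cite{BGGS20}. Appendix~\ref{app:graph} gives a short proof of the case we need.

\begin{lemma}\label{lem:graph}
Given a $3$-CNF $\psi$ on $s$ variables and an integer $t$ with $|t|\le2^s$, one can construct in polynomial time a bipartite graph $H$ of maximum degree at most $3$ with $|Z(H)|=|\SAT(\psi)-t|$. Moreover, it is \sP-hard under Turing reductions to approximate $|Z(H)|$ within a factor of $1.1$ on such graphs, under the promise that $Z(H)\ne0$.
\end{lemma}

\subsection{Two trigonometric gadgets}

Let $\chi(u)=\exp(2\pi\ii u/100)$. A \emph{trigonometric polynomial} is a Laurent polynomial in $\chi(u)$, viewed as a holomorphic function on the cylinder $\C/100\mathbb Z$. Let $\Omega=[-5,5]+\ii[0,1]$. Let $I_0$ be the bottom side of $\Omega$, oriented rightwards, and let $I_1$ be the top side, oriented leftwards. Put $\eta=e^{-50}$.

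\begin{lemma}\label{lem:gadget}
There are trigonometric polynomials $W,q$ with coefficients in $\mathbb Q[\ii]$, a number $Q\ge5$, and a closed polygonal curve $\Gamma$ with the following properties. The curve lies in $0\le\Im u\le2$ and winds once around the cylinder in the positive direction. It consists of $I_0$, $I_1$ and two finite unions of closed arcs $\Gamma_1,\Gamma_2$, overlapping only at endpoints. Furthermore:
\begin{enumerate}
\item[(a)] $W(0)=q(0)=1$, $W'(0)=0$, and $W''(0)=-2\lambda$ for a real $\lambda\ge1/2$. Also, $|W(t)|\le e^{-t^2/2}$ for $t\in I_0$.
\item[(b)] $0<|W|<3$ on $\Omega$. On $\Gamma_1$ and on the vertical sides of $\Omega$, $|W|<e^{-20}$. On $\Gamma_2$, $|W|<e^{-20}Q^{-3}$.
\item[(c)] $|q-1|<\eta$ on the sumset $I_0+\Omega$, and $|q|<\eta$ on $I_1+I_1$.
\item[(d)] The quantity $1+2|q(u+u')|$ is less than $Q$ for all $u,u'\in\Gamma$, and less than $5$ for all $u,u'\in I_0\cup I_1\cup\Gamma_1$.
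\end{enumerate}
\end{lemma}

The proof is in Appendix~\ref{app:gadget}, and Figure~\ref{fig:contour} shows the curve. These objects are fixed once and are built into the reduction. Let $h\ge1$ be an integer such that all exponents of $W$ and $q$ lie in $[-h,h]$. The inequalities in (b)--(d) are strict and hold on compact sets. So there is a constant $0<\rho<1/2$ such that each of them still holds when the argument of $W$ or $q$ moves by at most $\rho$ in the coordinate $y=\chi(u)$.

\begin{figure}[ht]
\centering
\begin{tikzpicture}[xscale=0.27,yscale=0.9]
\fill[black!12] (-5,0) rectangle (5,1);
\draw (-27,2)--(5,2)--(5,1)--(-20,1)--(-20,0)--(10,0)--(10,2)--(18,2);
\draw[->] (-27,2)--(-12,2);
\draw[very thick,->] (-5,0)--(5,0);
\draw[very thick,->] (5,1)--(-5,1);
\node at (0,0.5) {$\Omega$};
\node[below] at (0,0) {$I_0$};
\node[above] at (0,1) {$I_1$};
\node[below] at (15,2) {$\Gamma$};
\end{tikzpicture}
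\caption{The contour $\Gamma$, not to scale. On $\Omega$ we have $W(u)\approx e^{-u^2}$, with a saddle point at the middle of $I_0$. The segment $I_1$ can be deformed into $-I_0$ and the two vertical sides, where $W$ is small.}
\label{fig:contour}
\end{figure}

We amplify $q$ by the usual majority polynomial. Let $N$ be a large power of two, and let $d$ be the power of two with $\ln N\le d<2\ln N$, so that $d$ divides $N$. Define
\[
V=\sum_{j>d/2}\binom dj q^j(1-q)^{d-j}.
\]
Then $V(0)=1$, and always $|V|\le(|q|+|1-q|)^d$. If $|q|<\eta$, then $|V|\le2^d(\eta(1+\eta))^{d/2}\le e^{-20d}$. In the same way, $|V-1|\le e^{-20d}$ if $|q-1|<\eta$. Therefore
\begin{equation}\label{eq:V}
|V|^{N/d}\le(1+2|q|)^N,\qquad
|V|^{N/d}\le e^{-20N}\ \text{ if }|q|<\eta,\qquad
|V^{N/d}-1|\le N^{-10}\ \text{ if }|q-1|<\eta.
\end{equation}

\section{The Reduction, and Proof of Theorem~\ref{thm:main}}\label{sec:reduction}

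We first define the matrix. We then state the two lemmas proved in Sections~\ref{sec:minors} and~\ref{sec:rotations}, and derive our results from them.

\subsection{The matrix}

Let $H$ be a bipartite graph of maximum degree at most $3$, with vertex set $[m]=U_+\sqcup U_-$ and edge set $E$. Assume that $N$ is sufficiently large and that $m\le N^{1/4}$. Define
\[
F(u_1,\dots,u_m)=\prod_{v\in[m]}W(u_v)^N\prod_{vv'\in E}V(u_v+u_{v'})^{N/d}.
\]
Put $x_0=1$, $x_v=\chi(u_v)$ for $v\in U_+$, and $x_v=\chi(-u_v)$ for $v\in U_-$. Since $H$ is bipartite, each copy of $W$ or $V$ in $F$ is a Laurent polynomial $f(y)$ in a single ratio $y=x_v/x_{v'}$, with $v,v'\in\{0,\dots,m\}$. Its exponents lie in $[-k,k]$, where $k=h$ for $W$ and $k=hd$ for $V$. As $f(1)=1$, we can factor it as
\begin{equation}\label{eq:factor}
f(y)=y^{-k}\prod_{i=1}^{2k}\bigl(1+\alpha_i(y-1)\bigr)
=(x_vx_{v'})^{-k}\prod_{i=1}^{2k}\bigl(\alpha_ix_v+(1-\alpha_i)x_{v'}\bigr),
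\end{equation}
where some $\alpha_i$ may be zero. Neither $W$ nor $V$ vanishes on $|y-1|\le\rho$, so $|\alpha_i|\le1/\rho$. Multiplying these factorizations gives linear forms $L_1,\dots,L_n$ in $x_0,\dots,x_m$ with
\[
F=\frac{L_1(x)\cdots L_n(x)}{x_0^{\ell_0}\cdots x_m^{\ell_m}},
\qquad \ell_0=hNm,\qquad \ell_v=hN(1+\deg v),\qquad n=\sum_{v=0}^m\ell_v .
\]
In particular, $N\le\ell_v\le n\le CmN$.

Give each column $j\in[n]$ a \emph{type} $\tau(j)\in\{0,\dots,m\}$, with $\ell_v$ columns of type $v$. Our matrix is
\[
A_{ij}=\text{the coefficient of }x_{\tau(j)}\text{ in }L_i .
\]
Its entries have modulus at most $1+1/\rho$. We normalize its permanent by the efficiently computable number
\[
K=100^{-m}\Bigl(\frac{\pi}{\lambda N}\Bigr)^{m/2}\prod_{v=0}^m\ell_v!\ \ge\ 1.
\]

\begin{lemma}\label{lem:factor}
There are a number $K'=K(1+O(m/\sqrt N))$ and polynomials $\Phi$ and $\Err$ such that
\[
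\per(A+Y)=K'\bigl(Z(H)\,\Phi(Y)+\Err(Y)\bigr)\qquad\text{for all }Y\in\C^{n\times n},
\]
and the following hold.
\begin{enumerate}
\item[(a)] $\Err(Y)=\sum_P\varepsilon_PY^P$, with $|\varepsilon_P|\le e^{-cN}(C/N)^{|P|}$ for every matching $P$.
\item[(b)] $\Phi(Y)=\int\Match(Y\circ w(\xi))\,d\nu(\xi)$, where $\nu$ is a complex measure on a box around $0$ in $\R^{2m+1}$. On this box, the matrices $w(\xi)$ satisfy
\[
|w_{ij}(\xi)|\le C/N,\qquad |w_{ij}(\xi)-w_{ij}(0)|\le C\|\xi\|_\infty/N .
\]
\item[(c)] $\int d\nu=1$, the total variation satisfies $\|\nu\|\le1+Cm/\sqrt N$, and $\int e^{N\|\xi\|_\infty^2/8}\,d|\nu|\le Cm$.
\end{enumerate}
\end{lemma}

\subsection{The estimator}

Let $D\ge2$ and $\sigma\ge1$ be integers, and let $\omega=e^{2\pi\ii/D}$. Let $\zeta_1,\dots,\zeta_n$ be independent uniform $2D$th roots of unity, independent of $G$. From now on in this section,
\[
Y=\sigma\diag(\zeta)\,G.
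\]
The phases $\zeta_i$ let us treat noise that is not rotation invariant. For an absolute constant $C_1\ge1$ fixed in Section~\ref{sec:rotations}, define
\begin{equation}\label{eq:beta}
\kappa=\frac{C_1mD^4\sigma^2}{N},\qquad
\beta=m^2D\,(\kappa+N\kappa^D)+\frac{mD}{N^{1/4}} .
\end{equation}

\begin{lemma}\label{lem:rotate}
If $\beta$ is at most a sufficiently small absolute constant, then
\[
\E\Bigl|\prod_{p=1}^D\Phi(\omega^pY)-1\Bigr|^2\le C\beta .
\]
\end{lemma}

Together, the two lemmas show that a geometric mean of perturbed permanents recovers $|Z(H)|$.

\begin{theorem}\label{thm:estimator}
Let $\widehat Z=K^{-1}\prod_{p=1}^D|\per(A+\omega^pY)|^{1/D}$. If $\beta$ is at most a sufficiently small absolute constant, then with probability at least $9/10$,
\[
\bigl|\widehat Z-|Z(H)|\bigr|\le\tfrac1{10}\max(|Z(H)|,1).
\]
\end{theorem}

\begin{proof}
Write $Z=Z(H)$, $\Phi_p=\Phi(\omega^pY)$ and $\Err_p=\Err(\omega^pY)$. Given $\zeta$, the monomials $Y^P$ are orthogonal, and $\E|Y^P|^2\le(4\sigma^2)^{|P|}$. By Lemma~\ref{lem:factor}, the coefficient of $Y^P$ in $\Phi$ has modulus at most $2(C/N)^{|P|}$. Also,
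\[
\sum_P(C\sigma^2/N^2)^{|P|}\le(1+C\sigma^2/N^2)^{n^2}\le e^{Cm^2\sigma^2}.
\]
Hence $\E|\Phi_p|^2\le4e^{Cm^2\sigma^2}$ and $\E|\Err_p|^2\le e^{-2cN}e^{Cm^2\sigma^2}$. Let $\Lambda=10\sqrt D\,e^{Cm^2\sigma^2}$. By Markov's inequality, with probability at least $0.95$,
\[
|\Phi_p|\le\Lambda\quad\text{and}\quad|\Err_p|\le e^{-cN}\Lambda\qquad\text{for all }p.
\]
We have $Dm^2\sigma^2\le\beta N$ and $D\le\beta N^{1/4}$, so $(2\Lambda)^De^{-cN}\le100^{-D}$ when $\beta$ is small. Expanding the product then gives
\[
\Bigl|\prod_p(Z\Phi_p+\Err_p)-Z^D\prod_p\Phi_p\Bigr|\le\max(|Z|,1)^D\,100^{-D}.
\]
By Lemma~\ref{lem:rotate}, $|\prod_p\Phi_p-1|\le0.01$ with probability at least $0.99$. Suppose both events occur. Then $\prod_p|Z\Phi_p+\Err_p|^{1/D}$ is within $2\%$ of $|Z|$ if the integer $Z$ is nonzero, and is at most $0.01$ if $Z=0$. The theorem follows because $K'/K=1+O(\beta)$.
\end{proof}

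\subsection{Choosing the parameters}

Given $\mu=\mu(n)\le1$, take $\sigma=\lceil(2+1/\rho)/\mu\rceil$ and define
\[
M_p=\omega^{-p}\sigma^{-1}\diag(\zeta)^{-1}A\qquad(p=1,\dots,D).
\]
These matrices are independent of $G$, and their entries have modulus less than $\mu$. So each pair $(M_p,G)$ is a valid query. Moreover,
\[
|\per(A+\omega^pY)|=\sigma^n\,|\per(M_p+G)|.
\]
If all $D$ answers are correct within some factor, we obtain $\widehat Z$ within the same factor.

The numbers $-\alpha_i$ in~\eqref{eq:factor} are the roots of an explicit monic polynomial over $\mathbb Q[\ii]$. We can therefore compute $M_p$ to within $2^{-n^2}$ per entry in polynomial time~\cite{Pan02}, and we query this rounded matrix. With probability $1-O(n^{-2})$, all $|G_{ij}|\le n$. In that case rounding changes $\sigma^n\per(M_p+G)$ by at most $2^{-n^2+O(n\log n)}$. Since $K\ge1$, this is absorbed by $\Err_p$ in the proof above, and Theorem~\ref{thm:estimator} still holds.

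\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $H_0$ be a graph as in Lemma~\ref{lem:graph}, with $m_0$ vertices and $Z(H_0)\ne0$. We may assume that $m_0$ is large in terms of $\eps$. Let $H$ consist of $m_0^2$ disjoint copies of $H_0$, so that $m=m_0^3$ and $Z(H)=Z(H_0)^{m_0^2}$. Let $N$ be the least power of two that is at least $m^{10/\eps}$. Take $D=\lceil2/\eps\rceil$ and $\mu=n^{-1/2+\eps}$.

Then $\sigma^2=O(n^{1-2\eps})=O(mN^{1-2\eps})$. Since $m\le N^{\eps/10}$, we get $\kappa=O_\eps(m^2N^{-2\eps})\le N^{-\eps}$ and $N\kappa^D\le1/N$. Thus $\beta=o(1)$, and Theorem~\ref{thm:estimator} applies.

The probability that some query fails is at most $D\eps/20\le1/8$. So with probability at least $3/4$ we learn $|Z(H)|$ within a factor of $2\exp(n^{\eps/20})$. Now $n^{\eps/20}=O(m^{1/2+\eps/20})=o(m_0^2)$, so taking the $m_0^2$th root gives $|Z(H_0)|$ within a factor of $1+o(1)$. The median of independent repetitions makes the failure probability exponentially small. Lemma~\ref{lem:graph} completes the proof.
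\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:eth}]
Given $\psi$, take $H$ with $|Z(H)|=\SAT(\psi)$ and $m=s^{O(1)}$. Let $N=2^{\lceil\sqrt s\rceil}$, $D=2\lceil\sqrt s\rceil$ and $\mu=(\log n)^b/\sqrt n$. Then $\kappa=O_b(m^2D^4s^{-b})$. For a large enough constant $b$ we have $m^2D\kappa=o(1)$, and hence also $N\kappa^D\le N2^{-D}=1/N$. Thus $\beta=o(1)$. With probability at least $9/10-D/n$, our estimate of $\widehat Z$ is at most $0.2$ if $\psi$ is unsatisfiable and at least $0.45$ otherwise. The running time is $n^{O(1)}=2^{O(\sqrt s)}$.
\end{proof}

\section{Minors Retain the Count}\label{sec:minors}

This section proves Lemma~\ref{lem:factor}. Fix a matching $P$, and let $t_v$ be the number of columns of type $v$ that it meets. Define
\[
F_P=F\cdot\prod_{(i,j)\in P}\frac{x_{\tau(j)}}{L_i(x)} .
\]
This is a trigonometric polynomial in each $u_v$, because each $L_i$ is cancelled at most once. The permanent of $A_{-P}$ is $\prod_v(\ell_v-t_v)!$ times the coefficient of $\prod_vx_v^{\ell_v-t_v}$ in the product of the remaining linear forms. By homogeneity, that coefficient is the constant term of $F_P$. Hence
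\begin{equation}\label{eq:minor}
\per A_{-P}=100^{-m}\prod_{v=0}^m(\ell_v-t_v)!\int_{\Gamma^m}F_P(u)\,du .
\end{equation}

We first show that cancelling a linear form costs only a constant factor, even near one of its zeros.

\begin{claim}\label{claim:cancel}
Suppose that $f(y)$ and $g(y)=f(y)/\prod_{i=1}^k(1+\alpha_i(y-1))$ are nonzero Laurent polynomials, and that $1/2\le|y_0|\le2$. Then
\[
|g(y_0)|\le C^k\max_{|y-y_0|\le\rho}|f(y)|.
\]
If $f$ has no zero in this disc, then $|g(y_0)|\le C^k|f(y_0)|$.
\end{claim}

\begin{proof}
The average of $\log|1+\alpha(y-1)|$ over the circle $|y-y_0|=\rho$ is the logarithm of $\max(|1+\alpha(y_0-1)|,\rho|\alpha|)$. This maximum is at least $\rho/(\rho+3)$, because $1\le|1+\alpha(y_0-1)|+3|\alpha|$. By subharmonicity, $\log|g(y_0)|$ is therefore at most $k\log(1+3/\rho)$ plus the average of $\log|f|$ over the circle. If $f$ has no zero in the disc, that average equals $\log|f(y_0)|$.
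\end{proof}

On all the contours below, every $|x_v|$ and every relevant ratio $|x_v/x_{v'}|$ lies in $[1/2,2]$. The zero-free case of the claim, with $k=1$, gives
\begin{equation}\label{eq:L}
|L_i(x)|\ge c\qquad\text{for all }i\text{ and all }u\in I_0^m .
\end{equation}
The next claim is the center of the proof.

\begin{claim}\label{claim:contour}
For every matching $P$,
\[
\Bigl|\int_{\Gamma^m}F_P-Z(H)\int_{I_0^m}F_P\Bigr|\le C^{m+|P|}e^{-11N}.
\]
\end{claim}

\begin{proof}
Split the integral into $4^m$ terms by placing each vertex on one of $I_0,I_1,\Gamma_1,\Gamma_2$. In a given term, call a vertex \emph{free} if it lies on $I_1$ and all its neighbors lie on $I_0$. For each free vertex, use Cauchy's theorem to replace $I_1$ by $-I_0$ and the two vertical sides of $\Omega$, suitably oriented. This produces at most $6^m$ signed integrals over products of pieces of bounded length.

Consider the resulting terms in which every vertex lies on $I_0$. They come from the placements that use only $I_0$ and $I_1$ and in which every vertex on $I_1$ is free. The last condition says that the set $I$ of vertices on $I_1$ is independent. Each such placement gives one such term, with sign $(-1)^{|I|}$. These terms therefore sum to $Z(H)\int_{I_0^m}F_P$.

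We bound the integrand in every other term. Apply Claim~\ref{claim:cancel} to each vertex factor $W^N$ and each edge factor $V^{N/d}$, using the zero-free case for vertices on $I_0$. By Lemma~\ref{lem:gadget} and~\eqref{eq:V}, $|F_P|$ is at most $C^{|P|}$ times the product of the following weights.
\begin{center}
\begin{tabular}{ll|ll}
vertex & weight & edge & weight\\ \hline
on $I_0$ & $1$ & an end on $\Gamma_2$ & $Q^N$\\
on $I_1$ & $3^N$ & an end on $\Gamma_1$, none on $\Gamma_2$ & $5^N$\\
on $\Gamma_1$ or a vertical side & $e^{-20N}$ & both ends on $I_1$ & $e^{-20N}$\\
on $\Gamma_2$ & $(e^{-20}Q^{-3})^N$ & one end on $I_0$, the other in $\Omega$ & $1+N^{-10}$
\end{tabular}
\end{center}
The list of edges is complete because all neighbors of a vertex on a vertical side lie on $I_0$.

A \emph{defect} is a vertex on $\Gamma_1$, $\Gamma_2$ or a vertical side, or an edge with both ends on $I_1$. A vertex that is still on $I_1$ was not free, so it is adjacent to a defective vertex or is an end of a defective edge. Charge its weight to that defect. Charge each edge in the first row of the table to an end on $\Gamma_2$, and each edge in the second row to an end on $\Gamma_1$. Degrees are at most $3$, so each defect, together with its charges, has weight at most
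\[
(e^{-20}\cdot5^3\cdot3^3)^N\le e^{-11N}.
\]
The remaining weights multiply to at most $2$. Every term under consideration has at least one defect, so its integrand is at most $2C^{|P|}e^{-11N}$. Summing over the terms proves the claim.
\end{proof}

It remains to write the factorials in~\eqref{eq:minor} as averages of powers.

\begin{claim}\label{claim:gamma}
Let $r$ have density proportional to $r^\ell e^{-r}$ on $[\ell/2,2\ell]$, where $\ell$ is a large integer. For every integer $0\le t\le\ell$, both $(\ell-t)!/\ell!$ and $\E r^{-t}$ are at most $(e/\ell)^t$, and they differ by at most $C(C/\ell)^te^{-c\ell}$.
\end{claim}

\begin{proof}
The upper bounds follow from $\ell!/(\ell-t)!\ge(\ell!)^{t/\ell}\ge(\ell/e)^t$ and $r\ge\ell/2$. If $t>\ell/2$, they already imply the last assertion, since $(e/\ell)^t\le(e^3/\ell)^te^{-\ell}$.

Suppose $t\le\ell/2$, and let $R$ have density $R^\ell e^{-R}/\ell!$ on $(0,\infty)$. Then $\E R^{-t}=(\ell-t)!/\ell!$, and $r$ is $R$ conditioned on an event of probability $1-O(e^{-c\ell})$. The range $R>2\ell$ contributes $O(\ell^{-t}e^{-c\ell})$ to $\E R^{-t}$. The function $R^{\ell-t}e^{-R}$ increases on $[0,\ell/2]$, so that range contributes at most
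\[
(2/\ell)^t\,(\ell/2)^{\ell+1}e^{-\ell/2}/\ell!\le(2/\ell)^t\,\ell\,(\sqrt e/2)^\ell .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:factor}]
By Lemma~\ref{lem:gadget}(a), for $t\in I_0$ we have $|W(t)-e^{-\lambda t^2}|\le C|t|^3$, and both terms have modulus at most $e^{-t^2/2}$. Thus
\[
\int_{I_0}|W(t)^N-e^{-\lambda Nt^2}|\,dt\le\int_\R CN|t|^3e^{-(N-1)t^2/2}\,dt\le C/N .
\]
On $I_0^m$ the product of the edge factors is $1+O(N^{-9})$. It follows that both $J=\int_{I_0^m}F$ and $\int_{I_0^m}|F|$ equal
\begin{equation}\label{eq:J}
\Bigl(\frac{\pi}{\lambda N}\Bigr)^{m/2}\bigl(1+O(m/\sqrt N)\bigr).
\end{equation}
Set $K'=100^{-m}J\prod_v\ell_v!$, which has the required size.

Let $r_0,\dots,r_m$ be independent, with $r_v$ distributed as in Claim~\ref{claim:gamma} for $\ell=\ell_v$. Write $r_v=\ell_v(1+s_v)$ and $\xi=(u_1,\dots,u_m,s_0,\dots,s_m)$. Let $\nu$ be the product of the measure $F(u)\,du/J$ on $I_0^m$ with the law of $(s_0,\dots,s_m)$. Define
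\[
w_{ij}(\xi)=\frac{x_{\tau(j)}}{L_i(x)\,r_{\tau(j)}},
\]
and define $\Phi$ by the formula in (b). The bounds in (b) follow from~\eqref{eq:L} and $r_v\ge\ell_v/2\ge N/2$, because $x_v$ and $L_i(x)$ are both $1+O(\|u\|_\infty)$.

The first two assertions of (c) follow from the definition of $\nu$ and~\eqref{eq:J}. Under $|\nu|$, the marginal density of $u_v$ is at most $C\sqrt Ne^{-Nu_v^2/2}$. That of $s_v$ is at most $C\sqrt{\ell_v}\,e^{-\ell_vs_v^2/4}$, since $\ln(1+s)-s\le-s^2/4$ on $[-1/2,1]$. So each coordinate $\xi_k$ satisfies $\int e^{N\xi_k^2/8}\,d|\nu|\le C$. Summing over the coordinates gives the third assertion.

Finally, the coefficient of $Y^P$ in $\Phi$ is $J^{-1}\prod_v\E r_v^{-t_v}\int_{I_0^m}F_P$. By~\eqref{eq:expand} and~\eqref{eq:minor}, the identity in the lemma holds with
\[
\varepsilon_P=\frac1J\left(\prod_v\frac{(\ell_v-t_v)!}{\ell_v!}\int_{\Gamma^m}F_P
-Z(H)\prod_v\E r_v^{-t_v}\int_{I_0^m}F_P\right).
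\]
By Claim~\ref{claim:gamma}, each of the two products is at most $(e/N)^{|P|}$, and they differ by at most $Cm(C/N)^{|P|}e^{-cN}$. We also have $|Z(H)|\le2^m$, and $|\int_{I_0^m}F_P|\le C^{m+|P|}$ by~\eqref{eq:L}. Claim~\ref{claim:contour} and~\eqref{eq:J} now give
\[
|\varepsilon_P|\le(C\sqrt N)^m\,(C/N)^{|P|}\,e^{-cN}.
\]
Since $m\le N^{1/4}$, the first factor is absorbed by decreasing $c$. This proves (a).
\end{proof}

\section{Rotations Cancel the Noise}\label{sec:rotations}

This section proves Lemma~\ref{lem:rotate}, the last missing step of Theorem~\ref{thm:main}. Recall that $Y=\sigma\diag(\zeta)G$. We first fix points $\xi^{(1)},\dots,\xi^{(D)}$ in the box that carries $\nu$, and set
\[
\delta=\max_p\|\xi^{(p)}\|_\infty,\qquad
\Psi=\prod_{p=1}^D\Match\bigl(\omega^pY\circ w(\xi^{(p)})\bigr).
\]

\begin{claim}\label{claim:variance}
If the constant $C_1$ in~\eqref{eq:beta} is large enough and $\kappa\le1/2$, then
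\[
\E|\Psi-1|^2\le\exp\bigl(12n\kappa\delta^2+2n\kappa^D\bigr)-1 .
\]
\end{claim}

\begin{proof}
Identify $[n]^2$ with the edges of $K_{n,n}$. For $a\in\mathbb Z_{\ge0}^{n\times n}$, write $|a|=\sum a_{ij}$ and $Y^a=\prod Y_{ij}^{a_{ij}}$. Then $\Psi=\sum_a\gamma(a)Y^a$, where
\[
\gamma(a)=\sum_{\substack{P_1,\dots,P_D\text{ matchings}\\ \mathbf 1_{P_1}+\dots+\mathbf 1_{P_D}=a}}\ \prod_{p=1}^D\ \prod_{(i,j)\in P_p}\omega^p\,w_{ij}(\xi^{(p)}).
\]
If $|a|=k$, this sum has at most $\prod\binom D{a_{ij}}\le D^k$ terms. When all $\xi^{(p)}$ are zero, a cyclic shift of the matchings multiplies each term by $\omega^k$, so the sum vanishes for $0<k<D$. Changing the $k$ factors of each term one at a time and using Lemma~\ref{lem:factor}(b), we obtain
\begin{equation}\label{eq:gamma}
|\gamma(a)|\le k\delta\,(CD/N)^k\ \text{ if }0<k<D,\qquad
|\gamma(a)|\le(CD/N)^k\ \text{ for all }k.
\end{equation}

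If $\gamma(a)\ne0$, every row sum of $a$ lies in $[0,D]$. Averaging over $\zeta$ therefore removes all terms with $a\ne0$. So $\E\Psi=1$, and it suffices to bound
\[
\E|\Psi|^2=\sum_{a,b}T(a,b),\qquad
T(a,b)=\gamma(a)\,\overline{\gamma(b)}\;\E\bigl[Y^a\,\overline{Y^b}\bigr].
\]
View the support of $a+b$ as a subgraph of $K_{n,n}$. The weight $T(a,b)$ is a product over the connected components of this subgraph. Indeed, matchings in different components can be chosen separately, and different components involve different entries of $G$ and different phases $\zeta_i$. Hence $\E|\Psi|^2\le e^{\Xi}$, where $\Xi$ is the sum of $|T(a,b)|$ over pairs with nonempty connected support.

Suppose $T(a,b)\ne0$. Averaging over $\zeta$ shows that $a$ and $b$ have equal row sums, so $|a|=|b|=k$ for some $k$. Since $\E X=0$, no entry of $a+b$ equals $1$, so the support has at most $k$ edges. Every entry of $a+b$ is at most $2D$, so the moment assumption on $X$ gives
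\begin{equation}\label{eq:moment}
\bigl|\E[Y^a\,\overline{Y^b}]\bigr|\le(2D\sigma)^{2k}.
\end{equation}

We count the connected pairs of this kind. In a graph of maximum degree $\Delta$, a vertex lies in at most $(e\Delta)^{j-1}$ connected vertex sets of size $j$~\cite[Lemma 2.1]{BCKL13}. Applied to the line graph, this shows that $K_{n,n}$ has at most $n^2(2en)^{j-1}$ connected sets of $j$ edges. On a given set of $j\le k$ edges there are at most $4^k$ choices for each of $a$ and $b$. The number of pairs for a given $k$ is thus at most $n(100n)^k$.

Since $n\le CmN$, we can choose $C_1$ so that $100n\,(CD/N)^2(2D\sigma)^2\le\kappa$. Then~\eqref{eq:gamma} and~\eqref{eq:moment} give
\[
\Xi\le n\delta^2\sum_{1\le k<D}k^2\kappa^k+n\sum_{k\ge D}\kappa^k\le12n\kappa\delta^2+2n\kappa^D .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:rotate}]
Let $\theta=96n\kappa/N+2n\kappa^D\le Cm(\kappa+N\kappa^D)$. For small $\beta$ we have $\theta\le1$ and $\kappa\le1/2$. The exponent in Claim~\ref{claim:variance} is at most $\theta(1+N\delta^2/8)$. By convexity, $e^{\theta z}-1\le\theta e^z$ for $z\ge0$. Hence
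\[
\E|\Psi-1|^2\le e\,\theta\,e^{N\delta^2/8}\le e\,\theta\sum_{p=1}^De^{N\|\xi^{(p)}\|_\infty^2/8}.
\]
As $\int d\nu=1$, we have $\prod_p\Phi(\omega^pY)-1=\int(\Psi-1)\,d\nu^{\otimes D}$. Also, $\|\nu\|^D\le\exp(CmD/\sqrt N)\le2$. By the Cauchy--Schwarz inequality and Lemma~\ref{lem:factor}(c),
\[
\E\Bigl|\prod_p\Phi(\omega^pY)-1\Bigr|^2
\le2\int\E|\Psi-1|^2\,d|\nu|^{\otimes D}
\le CmD\theta\le C\beta .\qedhere
\]
\end{proof}

\appendix

\section{Proof of Lemma~\ref{lem:graph}}\label{app:graph}

By the parsimonious Cook--Levin reduction, we can construct a CNF $\phi$ in variables $z_1,z_2,\dots$ with
\[
\sum_{z\text{ satisfying }\phi}(-1)^{z_1}=\SAT(\psi)-t.
\]
Create a vertex for each literal, and one more vertex $z_*$. Join each $z_i$ to $\bar z_i$, and join $z_*$ to $\bar z_1$. Add to $\phi$ the clauses $z_i\vee\bar z_i$ and $z_*\vee\bar z_1$. For each clause, create a vertex adjacent to the members of the clause.

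Summing over the state of a clause vertex gives $1$ if some member of the clause is in the independent set, and $1-1=0$ otherwise. So the surviving sets correspond to satisfying assignments. Each contains exactly one literal of each variable, and contains $z_*$ exactly when $z_1$ is true. The graph therefore has $Z=\pm(\SAT(\psi)-t)$.

Next consider the following operation, a special case of which appears in~\cite{Cso09}. Replace a vertex $v$ by a path $v,a,b,v'$, and divide its old edges arbitrarily between $v$ and $v'$. Summing over the states of $a$ and $b$ gives $1-\mathbf 1[v\notin I]-\mathbf 1[v'\notin I]$. Including the signs of $v$ and $v'$, the total weight is $-1$ if neither is in $I$, is $0$ if exactly one is, and is $1$ if both are. So the operation multiplies $Z$ by $-1$. It can turn a vertex of degree $k\ge4$ into vertices of degrees $3$ and $k-1$, so repeated use brings the maximum degree down to $3$. Then apply it once for each edge, giving only that edge to $v'$. This replaces every edge by a path of length $4$ and makes the graph bipartite.

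For the hardness statement we use a search of the kind in~\cite{AA13}. Maintain an integer $t$ with $g=\SAT(\psi)-t\ge1$, starting from $t=-1$. Obtain an estimate $\hat g$ of $g$ within a factor of $1.1$. If $\hat g<1.5$, then $g=1$ and we are done. Otherwise $g\ge2$, and we add $\lceil\hat g/3\rceil$ to $t$. This increment lies between $g/3.3$ and $g-1$, so the search ends after $O(s)$ rounds.\qed

\section{Proof of Lemma~\ref{lem:gadget}}\label{app:gadget}

We use the following consequence of the theorems of Mergelyan and Runge; see~\cite[Chapter II]{Gam69}.

\begin{theorem}\label{thm:mergelyan}
Let $S\subset\C\setminus\{0\}$ be compact, and suppose that every component of its complement in the Riemann sphere contains $0$ or $\infty$. Then every function that is continuous on $S$ and holomorphic in its interior is a uniform limit on $S$ of Laurent polynomials.
\end{theorem}

Through the map $\chi$, this gives approximation by trigonometric polynomials on a compact subset of the cylinder, provided that every component of its complement contains an end of the cylinder.

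\paragraph{The curve.}
Let $\Gamma$ be the polygon with successive vertices
\[
5+2\ii,\quad5+\ii,\quad-20+\ii,\quad-20,\quad10,\quad10+2\ii,\quad105+2\ii .
\]
It is a simple closed curve on the cylinder, it winds once, and it contains $I_0$ and $I_1$ with the right orientations. Let $\Gamma_*$ be the hairpin in $\Gamma$ that runs from $5+\ii$ through $-20+\ii$ and $-20$ to $5$.

\paragraph{The polynomial $q$.}
Both $\Gamma_*+\Gamma_*$ and $I_0+\Omega$ lie in
\[
S_q=\bigl([-40,10]+\ii[0,1]\bigr)\cup\bigl([-40,-15]+\ii[0,2]\bigr)\cup\bigl([-15,10]+2\ii\bigr).
\]
The complement of $S_q$ in the cylinder is connected. Define a function on $S_q$ that equals $1$ on the two rectangles, decreases linearly to $0$ along $[-15,-10]+2\ii$, and equals $0$ on $[-10,10]+2\ii=I_1+I_1$. By Theorem~\ref{thm:mergelyan}, some trigonometric polynomial with coefficients in $\mathbb Q[\ii]$ is within $\eta/3$ of this function. Add a constant to make its value at $0$ equal to $1$, and call the result $q$. Then (c) holds, and $|q|<2$ on $\Gamma_*+\Gamma_*$.

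By continuity, we can extend $\Gamma_*$ along $\Gamma$ by a short segment at each end, to an arc $\Gamma_*'$ with $|q|<2$ on $\Gamma_*'+\Gamma_*'$. Let $\Gamma_1$ be the closure of $\Gamma_*'\setminus(I_0\cup I_1)$, and let $\Gamma_2$ be the closure of $\Gamma\setminus\Gamma_*'$. Choose $Q\ge5$ larger than the maximum of $1+2|q|$ on $\Gamma+\Gamma$. Then (d) holds.

\paragraph{The polynomial $W$.}
Let $B=[-20,5]+\ii[-1,1]$ and $S_W=\Gamma\cup B$. We have $\Gamma\cap B=\Gamma_*$. The complement of $S_W$ has two components, one containing each end of the cylinder. Define $W_0$ on $S_W$ to be $e^{-u^2}$ on $B$, to be $0$ on $\Gamma_2$, and to interpolate linearly along the two short segments. Since $|e^{-u^2}|=\exp((\Im u)^2-(\Re u)^2)$, we have $e^{-25}\le|W_0|\le e$ on $\Omega$. We also have $|W_0|\le e^{-24}$ on $\Gamma_1$ and on the vertical sides of $\Omega$.

Theorem~\ref{thm:mergelyan} gives trigonometric polynomials $\sum_kc_k\chi^k$ arbitrarily close to $W_0$ on $S_W$. As $B$ contains the unit disc, their values and first two derivatives at $0$ tend to $(1,0,-2)$. Adding a small combination of $1,\chi,\chi^{-1}$ makes these three values exact. The coefficients then satisfy
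\[
\sum_kc_k=1,\qquad\sum_kkc_k=0,\qquad\Im\sum_kk^2c_k=0 .
\]
Solutions over $\mathbb Q[\ii]$ are dense among the solutions of these equations. So for any $\eta'>0$ there is a $W$ with coefficients in $\mathbb Q[\ii]$ such that $|W-W_0|\le\eta'$ on $S_W$, $W(0)=1$, $W'(0)=0$, and $W''(0)$ is real and within $2\eta'$ of $-2$.

For small $\eta'$ this gives (b). The function $W(u)-e^{-u^2}$ has a double zero at $0$, so by the maximum principle it is at most $\eta'|u|^2$ in modulus on the unit disc. The same bound is immediate on the rest of $I_0$. Hence $|W(t)|\le e^{-t^2}+\eta't^2\le e^{-t^2/2}$ on $I_0$ when $\eta'$ is small, which gives (a).\qed

\section{Proof of Proposition~\ref{prop:barrier}}\label{app:barrier}

We may assume that $n$ is large. Koehler and Leung~\cite[Theorem 1.1]{KL26b} proved that a standard complex Gaussian matrix satisfies $\Pr[|\per G|\le\gamma\sqrt{n!}]\le Cn\gamma^2$ for all $\gamma>0$. As in their Section~4, the bound extends to $G+M$. Given the other rows, the permanent is a linear function of one row, so it is a shifted circular Gaussian. Removing the shift of that row can only increase the probability of a disc centered at $0$, and we can do this for each row in turn. Thus
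\begin{equation}\label{eq:anti}
\Pr\bigl[|\per(G+M)|\le n^{-2}\sqrt{n!}\bigr]=O(n^{-3}).
\end{equation}

Write $f(t)=\per(G+tM)=\sum_kf_kt^k$. Permanents of distinct minors of $G$ are orthogonal, so
\[
\E|f_k|^2\le\binom nk^2(k!\,\mu^k)^2(n-k)!\le n!\,(n\mu^2)^k=n!\,n^{-2\eps k}.
\]
Let $r=\lceil4/\eps\rceil$ and $t_p=n^{-3}e^{2\pi\ii p/r}$ for $p\in[r]$. For $0\le k<r$, define
\[
\tilde f_k=\frac1r\sum_{p=1}^rf(t_p)\,t_p^{-k}=\sum_{j\ge0}f_{k+jr}\,n^{-3jr}.
\]
Then $|f(1)-\sum_{k<r}\tilde f_k|\le\sum_{k\ge r}|f_k|$. The right side has $L^2$ norm $O(n^{-4}\sqrt{n!})$, so it is at most $n^{-3}\sqrt{n!}$ with probability $1-O(n^{-2})$.

The law of $G+t_pM$ is within total variation distance $O(|t_p|\,\|M\|_F)=O(n^{-2})$ of the law of $G$. So with probability $1-O(n^{-2})$, an oracle for \GPE{} returns all the values $f(t_p)$ to relative error $n^{-3r-4}$, and all of them have modulus at most $n\sqrt{n!}$. From these answers we compute $\sum_{k<r}\tilde f_k$, and hence $f(1)$, to additive error $O(n^{-3}\sqrt{n!})$. By~\eqref{eq:anti}, this is a relative error of $O(1/n)$ with probability $1-O(n^{-2})$.\qed

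\end{document}
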